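\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{cor}[thm]{Corollary}
 \newtheorem{prop}[thm]{Proposition}
 \newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
 \newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hig}{{\rm Hig}}
\newcommand{\fix}{{\rm Fix}}
\newcommand{\isom}{{\rm Isom}}
\newcommand{\prob}{{\rm Prob}}
\newcommand{\acts}{\curvearrowright}

\begin{document}

\title[Rigidity of Higman's group]{Rigidity of Higman's group\\ in measure equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every countable group measure equivalent to Higman's group on four generators is virtually isomorphic to it, and is isomorphic to it if it is torsion-free.
All ergodic, free and probability-measure-preserving actions of Higman's group are shown to be W$^*$-superrigid.
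We also obtain rigidity and classification for the groups in which the four defining relations are replaced with arbitrary non-unimodular Baumslag-Solitar relations.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec-int}

Higman \cite{higman} introduced the group
\[\hig =\langle\, a_1, a_2, a_3, a_4\mid a_ia_{i+1}a_i^{-1}=a_{i+1}^2,\ i\in \Z/4\Z\,\rangle\]
and showed that it is infinite and has no proper subgroup of finite index.
Horbez and Huang \cite{hh} proved that the analogous groups on five or more generators are rigid in measure equivalence.
Their theorem leaves open the case of Higman's original group (see also \cite{sv} for a recent account of these groups).
The purpose of this paper is to settle that case.
All discrete groups are assumed to be countable.

\begin{defn}[\cite{gromov}]
A {\it coupling} of discrete groups $\Gamma$ and $\Lambda$ is a standard Borel space $\Sigma$ with a non-zero $\sigma$-finite measure $m$ and a measure-preserving action of $\Gamma \times \Lambda$ such that each of the two groups acts freely and has a Borel fundamental domain of finite measure.
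If a coupling exists, then $\Gamma$ and $\Lambda$ are called {\it measure equivalent (ME)}.
\end{defn}

Passing to a finite index subgroup, or to the quotient by a finite normal subgroup, does not change the ME class.
A group is called {\it ME rigid} if its whole class is obtained from it by these operations and their inverses.
In the following theorem, $\Z/4\Z$ acts on $\hig$ by rotating the generators.

\begin{thm}\label{thm-hig}
A discrete group $\Delta$ is ME to $\hig$ if and only if there is a homomorphism $\Delta \rightarrow \hig \rtimes \Z/4\Z$ whose kernel is finite and whose image contains $\hig$.
In particular, $\hig$ is ME rigid, and every torsion-free group ME to $\hig$ is isomorphic to $\hig$.
\end{thm}

We next turn to actions.
By a {\it free p.m.p.\ action} we mean an essentially free, measure-preserving action on a standard probability space.

\begin{thm}\label{thm-action}
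Let $\hig \acts (W, \mu)$ and $\Delta \acts (W', \mu')$ be ergodic free p.m.p.\ actions, where $\Delta$ is any discrete group.
Suppose that they are orbit equivalent, or merely that $L^{\infty}(W)\rtimes \hig$ and $L^{\infty}(W')\rtimes \Delta$ are isomorphic.
Then $\Delta$ is isomorphic to $\hig$, and the actions are conjugate.
\end{thm}

Our argument covers all the generalized Higman groups on four generators,
\begin{equation}\label{eq-pres}
H=\langle\, a_1, a_2, a_3, a_4\mid a_ia_{i+1}^{m_i}a_i^{-1}=a_{i+1}^{n_i},\ i\in \Z/4\Z\,\rangle,
\end{equation}
where $m_i$ and $n_i$ are non-zero integers with $|m_i|\neq |n_i|$.
After inverting some of the generators and relations, we may assume that $0<m_i<|n_i|$.
Let $R$ be the group of all $r\in \Z/4\Z$ with $(m_{i+r}, n_{i+r})=(m_i, n_i)$ for every $i$, and put $\widehat{H}=H\rtimes R$.

\begin{thm}\label{thm-gen}
Let $H$ be the group in (\ref{eq-pres}), with $0<m_i<|n_i|$ for every $i$.
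\begin{enumerate}
\item[(i)] Every discrete group ME to $H$ has a homomorphism into $\widehat{H}$ with finite kernel and with image of finite index.
\item[(ii)] A second such group, with parameters $0<m_i'<|n_i'|$, is ME to $H$ if and only if the sequence $(m_i', n_i')_i$ is a rotation of $(m_i, n_i)_i$.
\item[(iii)] If ergodic free p.m.p.\ actions of $H$ and of a discrete group have isomorphic crossed products, then they are virtually conjugate.
\end{enumerate}
\end{thm}

Together with \cite{hh}, this shows that the generalized Higman groups on any number $k\geq 4$ of generators are ME rigid.

We follow the scheme devised by Kida \cite{kida} for amalgamated free products.
One shows that every self-coupling matches the vertex groups of a splitting, recovers the edges from intersections of vertex groups, and so obtains an equivariant map from the coupling into the automorphism group of the associated complex.
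Furman's representation theorem \cite{furman-mer} then deals with unknown groups.
In \cite{kida}, the vertex groups are located by means of property (T) and a theorem of Adams and Spatzier \cite{as}.
In \cite{hh}, where the same scheme is used, they are located by means of a CAT$(-1)$ metric.
Neither is available here.
The vertex groups are Baumslag-Solitar groups, and Martin \cite{martin} showed that the square complex $X$ on which $\hig$ acts contains uncountably many flats.

The new result of this paper is Theorem \ref{thm-ell}, which locates the vertex groups in spite of the flats.
We use the two Bass-Serre trees coming from the two ways of writing $H$ as an amalgamated free product.
There are two cases.
Suppose that all vertex groups are amenable, as for $\hig$, and that they are not matched.
We show that the factors of the amalgams then preserve finite sets of ends, and we get a contradiction by reading the coupling in the opposite direction.
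If some vertex group is not amenable, then we combine a percolation argument with a bound on the width of periodic strips in $X$.

Several ingredients have earlier sources.
The use of ends and medians goes back to Adams \cite{adams-tree}, \cite{adams-hyp}.
Lemma \ref{lem-merge} is a variant of a phenomenon known for amenable subrelations of treeable relations (compare \cite{adams-tree} and \cite{bowen}).
The growth of exponents in Lemma \ref{lem-strip} is in the spirit of Martin's proof that $\hig$ contains no copy of $\Z^2$.
Combinatorial rigidity of the Higman complexes was discovered in \cite{hh}.
We claim no novelty for Proposition \ref{prop-comb}, and include a short proof for completeness.

\medskip

\noindent {\bf Organization of the paper.}
Section \ref{sec-geom} contains the geometry of $X$ and of the two trees.
In Section \ref{sec-field}, we attach virtual fixed points and ends to a subgroup acting through a coupling.
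Theorem \ref{thm-ell} is proved in Section \ref{sec-ell}.
In Section \ref{sec-red}, couplings are reduced to isomorphisms of complexes.
The theorems above are deduced in Section \ref{sec-rig}.

\medskip

\noindent {\bf Notation.}
The sets of vertices and of edges of a complex $K$ are written $V(K)$ and $E(K)$, and the set of ends of a tree $T$ is written $\partial T$.
The distance between two edges of a tree is that between their midpoints.
If a group $G$ acts on a set, then $G_x$ is the stabilizer of $x$.
We write $\prob(Z)$ for the set of probability measures on $Z$, and $\Vert \cdot \Vert$ for the total variation norm.

\section{The square complex and its two trees}\label{sec-geom}

This section does not involve couplings.
We work in the following setting.

\medskip

\noindent {\bf Assumption $(\star)$}: Let $H$ be the group in (\ref{eq-pres}), with $0<m_i<|n_i|$ for every $i$.
We put
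\[A_i=\langle a_i\rangle,\quad B_i=\langle a_i, a_{i+1}\rangle,\quad F_1=\langle a_1, a_3\rangle,\quad F_2=\langle a_2, a_4\rangle.\]

\subsection{Baumslag-Solitar groups}

\begin{lem}\label{lem-bs}
Let $B=\langle\, t, a\mid ta^mt^{-1}=a^n\,\rangle$ with $0<m<|n|$.
\begin{enumerate}
\item[(i)] If $t^pa^qt^{p'}a^{q'}=1$ and all four exponents are non-zero, then $p'=-p$, $q'=-(n/m)^pq$ and $\max \{ |q|, |q'|\} >|p|$.
\item[(ii)] The conjugates of $\langle a\rangle$ are pairwise commensurable and meet $\langle t\rangle$ trivially.
The subgroup $\langle t\rangle$ is malnormal.
\item[(iii)] If $m=1$, then $B$ is amenable.
If $m\geq 2$, then the centralizer of $a^n$ contains a free group of rank two.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a$ and $t$ act on the real line by $x\mapsto x+1$ and $x\mapsto (n/m)x$.
This gives the two equalities in assertion (i).
The numerator $n_0$ of $n/m$ in lowest terms satisfies $|n_0|\geq 2$, and $n_0^{|p|}$ divides $q$ or $q'$.
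The inequality follows.

The first statement in assertion (ii) follows from the defining relation and from counting the exponent of $t$.
Suppose that $gt^kg^{-1}=t^l\neq 1$.
Then $k=l$, and $g$ acts by a translation on the axis of $t$ in the Bass-Serre tree of $B$.
Hence $g=a^qt^p$, where $a^q$ commutes with $t^k$.
By assertion (i), we have $q=0$.

If $m=1$, then $B$ is solvable.
If $m\geq 2$, then $a$ and $tat^{-1}$ generate an amalgamated free product in which $a^n$ is central.
Its quotient by $\langle a^n\rangle$ is $\Z/n\Z \ast \Z/m\Z$, which contains a free group of rank two.
\end{proof}

\subsection{Fixed points}

The group $H$ is the fundamental group of a square of groups with trivial face group, cyclic edge groups and Baumslag-Solitar vertex groups.
The links of the local developments are simple bipartite graphs.
Therefore the square of groups is developable, and its development $X$ is a CAT$(0)$ square complex (see Chapter II.12 in \cite{bh}).
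In particular, $B_i$ is the group in Lemma \ref{lem-bs} with $t=a_i$ and $a=a_{i+1}$.

The squares of $X$ are identified with the elements of $H$.
The square $g$ has corners $gB_i$ and sides $gA_i$.
We say that the edge $gA_i$ has {\it type} $i$, and we orient it from $gB_{i-1}$ to $gB_i$.
We write $u\rightarrow v$ if there is an edge oriented from $u$ to $v$.
The boundary of each square is an oriented cycle.
By Lemma \ref{lem-bs} (ii), edges with a common origin have commensurable stabilizers.

We use the standard properties of hyperplanes \cite{sageev}.
The hyperplanes dual to edges of odd type are pairwise disjoint, and they are the edges of a tree $T_1$.
A vertex of $T_1$ corresponds to a connected component of the union of the edges of even type.
All edges in such a component have the same type.
Exchanging the parities, we get a tree $T_2$.
The group $H$ acts on both trees without inversions, and $T_1$ is the Bass-Serre tree of
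\begin{equation}\label{eq-ama}
H=\langle a_1, a_2, a_3\rangle \ast_{F_1}\langle a_3, a_4, a_1\rangle,\qquad F_1=A_1\ast A_3.
\end{equation}
The squares met by an edge of $T_j$ form a left coset of $F_j$, with which that edge is identified.
The projections $\pi_j\colon V(X)\rightarrow V(T_j)$ embed $V(X)$ isometrically into $V(T_1)\times V(T_2)$ for the combinatorial metrics.
Two hyperplanes cross in at most one square.
For $h\in E(T_1)$, the hyperplanes crossing $h$ are thus the edges of a subtree $T_2(h)$ of $T_2$, which is an isomorphic copy of the tree $h$.
The same holds with the two trees exchanged.

\begin{lem}\label{lem-fix}
Under Assumption $(\star)$, we have the following for $j=1, 2$.
\begin{enumerate}
\item[(i)] If $g\in H\setminus \{ 1\}$ fixes a point of $X$, then its fixed set is a vertex or a union of edges with a common origin.
\item[(ii)] A subgroup with a finite orbit in $V(T_1)\times V(T_2)$ fixes a vertex of $X$.
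\item[(iii)] If $g\in H\setminus \{ 1\}$ fixes a vertex of each of $T_1$ and $T_2$, then its fixed set in $T_j$ has diameter at most two.
\item[(iv)] For $u\in V(X)$, all orbits of $H_u$ in $E(T_j)$ are infinite.
\item[(v)] For $e\in E(X)$, no probability measure on $\partial T_j$ is invariant under $H_e$.
\end{enumerate}
\end{lem}

\begin{proof}
The fixed set in assertion (i) is a connected subcomplex without squares.
If it contains an edge ending at $v$, then it contains no other edge at $v$, by Lemma \ref{lem-bs} (ii).
This proves assertion (i).
The subgroup in assertion (ii) has bounded orbits in $X$ and so fixes a point.
It preserves types and hence fixes a vertex.

Suppose that a subgroup fixes a vertex of $X$ and preserves a hyperplane.
It then fixes the projection of the vertex to the hyperplane, and hence fixes an edge dual to the hyperplane.
Assertion (iv) follows because $H_u$ is not virtually cyclic.
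Together with assertions (i) and (ii), this also shows that for $g$ as in assertion (iii), every edge of $T_j$ fixed by $g$ contains $\pi_j(u)$, where $u$ is the common origin of the edges of $X$ fixed by $g$.
Assertion (iii) follows.

Let $u$ be the origin of $e$.
We have just seen that $H_e$ acts freely on the set of edges of $T_j$ not containing $\pi_j(u)$.
The set of ends lying beyond such an edge therefore has infinitely many disjoint translates under $H_e$.
Countably many of these sets cover $\partial T_j$, and assertion (v) follows.
\end{proof}

A {\it frame} is a pair $(\gamma, s)$ of a geodesic segment $\gamma$ of length three in one of the two trees and a vertex $s$ of the other.
By Lemma \ref{lem-fix} (iii), $H$ acts freely on the set of frames.

Let us call a standard Borel $H$-space $Z$ {\it amenable} if there are Borel maps $\mu_n\colon Z\rightarrow \prob(H)$ with $\Vert \mu_n(gz)-g\mu_n(z)\Vert \rightarrow 0$ for all $g\in H$ and $z\in Z$.
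A countable $H$-set with amenable stabilizers is an example.

\begin{lem}\label{lem-amen}
The $H$-space $\partial T_1\times \partial T_2$ is amenable.
\end{lem}

\begin{proof}
Fix base vertices in the two trees.
Given $(\xi, \eta)$, take the uniform measure on the frames $(\gamma, s)$ such that $\gamma$ is one of the first $n$ segments of length three on the ray to $\xi$, and $s$ is one of the first $n$ vertices on the ray to $\eta$.
These measures are asymptotically equivariant because two rays to the same end eventually coincide.
Push them forward by an equivariant map from the set of frames into $H$.
\end{proof}

\subsection{Periodic strips}

We say that an element of $F_1=A_1\ast A_3$ is {\it $L$-bounded} if every syllable $a_i^p$ of its normal form satisfies $|p|\leq L$.

\begin{lem}\label{lem-strip}
Let $w, w'\in F_1\setminus \{ 1\}$ be $L$-bounded, and suppose that $x\in H$ satisfies $x^{-1}wx=w'$.
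Then the edges $F_1$ and $xF_1$ of $T_1$ are at distance at most $2L$.
\end{lem}

\begin{proof}
Let $F_1=h_0, h_1,\ldots, h_d=xF_1$ be the consecutive edges of a geodesic in $T_1$.
All of them are fixed by $w$.
We may assume $d\geq 2$.
By Lemma \ref{lem-fix} (iii), $w$ has an axis in $T_2$, with consecutive edges $f_k$, $k\in \Z$.
The axis lies in each of the $w$-invariant subtrees $T_2(h_j)$.
Let $x_{j, k}\in H$ be the square in which $h_j$ and $f_k$ cross.

The element $x_{j, k}^{-1}x_{j, k+1}$ is a non-zero power of $a_1$ or $a_3$, and the letter depends only on $k$ and alternates with $k$.
Likewise $x_{j, k}^{-1}x_{j+1, k}$ is a non-zero power of $a_2$ or $a_4$, and the letter depends only on $j$ and alternates with $j$.
In this way every edge of the grid $\{ 0,\ldots, d\} \times \Z$ carries a power $a_i^p$.
We call $|p|$ its weight.
The weights are periodic in $k$, and so are bounded.
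On the two boundary lines they come from the cyclically reduced forms of $w$ and $w'$, and so are at most $2L$.

Consider an edge off the boundary, with letter $a_i$.
One of the two faces of the grid containing it has letters $a_i$ and $a_{i+1}$.
Applying Lemma \ref{lem-bs} (i) to the relation read around that face, we find in it a perpendicular edge of larger weight.
Start from an edge on the line $j=\lfloor d/2\rfloor$ and repeat this move.
Since the weights are bounded, we arrive at the boundary.
Each move changes the first coordinate of the midpoint by $1/2$, so at least $d-1$ moves are made.
The last weight is thus at least $d$, and $d\leq 2L$.
\end{proof}

\subsection{Isomorphisms between the complexes}

Let $H'$ be a second group satisfying Assumption $(\star)$, with complex $X'$.
We write $\isom(X, X')$ for the set of cellular isomorphisms preserving the orientation of edges.
Through its action on squares, such an isomorphism is a bijection from $H$ onto $H'$.

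\begin{prop}\label{prop-comb}
For any $\varphi \in \isom(X, X')$, there are $r\in \Z/4\Z$ and an isomorphism $\alpha \colon H\rightarrow H'$ such that
\[\varphi(g)=\varphi(1)\alpha(g),\quad \alpha(a_i)=a_{i+r}',\quad (m_i, n_i)=(m_{i+r}', n_{i+r}')\]
for all $g\in H$ and all $i$.
In particular, $\isom(X, X)=\widehat{H}$.
\end{prop}

\begin{proof}
On each square, $\varphi$ rotates the types of the sides.
The rotation is the same for adjacent squares, and so is a constant $r$.
Thus $\varphi(ga_i^p)=\varphi(g)(a_{i+r}')^{f(p)}$ for some bijection $f=f_{g, i}$ of $\Z$ fixing $0$.

In the group $B$ of Lemma \ref{lem-bs}, let $\mathcal{I}$ be the family of the sets
\[I(\ell)=\{\, p\in \Z \mid t^p\langle a\rangle \cap \ell \neq \emptyset \,\},\]
where $\ell$ runs through the left cosets of $\langle t\rangle$ other than $\langle t\rangle$.
This family is invariant under translations.
Its members are intervals, being intersections of two lines in the Bass-Serre tree of $B$.
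Every non-empty member is a translate of
\[I(a^q\langle t\rangle)=\{\, p\in \Z \mid t^{-p}a^qt^p\in \langle a\rangle \,\}\]
for some $q\neq 0$, and each $p$ in this set satisfies $(m/n)^pq\in \Z$.
Hence all members are bounded above, and they are finite if $m$ does not divide $n$.
For $q=m$, we get $(-\infty, 0]$ if $m$ divides $n$, and $\{ -1, 0\}$ otherwise.
In the first case, the infinite members of $\mathcal{I}$ are exactly the half-lines $(-\infty, p]$.
In the second case, its two-element members are exactly the pairs of consecutive integers.
The bijection $f$ carries the family for $B_i$ onto that for $B_{i+r}'$.
It follows that $f(p)=\varepsilon p$ with $\varepsilon =\varepsilon_{g, i}=\pm 1$.

Read the $i$-th defining relation from $g$ and apply $\varphi$.
Lemma \ref{lem-bs} (i) gives $|n_i/m_i|=|n_{i+r}'/m_{i+r}'|^{\varepsilon}$, so $\varepsilon =1$.
Hence $\varphi(ga_i)=\varphi(g)a_{i+r}'$ for all $g$ and $i$, and $\alpha(g)=\varphi(1)^{-1}\varphi(g)$ is an isomorphism.
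The parameters agree because $m_i$ is the least $q>0$ with $a_ia_{i+1}^qa_i^{-1}\in A_{i+1}$.
\end{proof}

\section{Couplings and invariant fields}\label{sec-field}

In this section, $\Lambda$ is a group satisfying Assumption $(\star)$, with trees $T_1$ and $T_2$, and $(\Sigma, m)$ is a coupling of a discrete group $\Gamma$ and $\Lambda$.
We describe how subgroups of $\Gamma$ act on the trees through $\Sigma$.
Statements about points of $\Sigma$ are meant up to null sets.
We identify $\Sigma /\Lambda$ and $\Sigma /\Gamma$ with fundamental domains, so that both are finite measure spaces.

\subsection{Virtual fixed points and ends}

\begin{defn}
Let $Z$ be a standard Borel $\Lambda$-space.
A {\it field} in $Z$ is a $\Lambda$-equivariant Borel map $F$ from $\Sigma$ into the set of finite, possibly empty, subsets of $Z$.
For a subgroup $A$ of $\Gamma$, we call $F$ an {\it $A$-field} if $F(a\omega)=F(\omega)$ for all $a\in A$.
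\end{defn}

Finite unions and products of $A$-fields are $A$-fields, and so are their images under equivariant Borel maps.
An $A$-field can be restricted to an $(A\times \Lambda)$-invariant subset of $\Sigma$ by declaring it empty elsewhere.

If $Z$ is countable, then $\Sigma \times Z$ is $\sigma$-finite, and there is a countable union of $A$-fields which contains every $A$-field.
We denote it by $\fix_A^Z(\omega)$, and by $\fix_A^j(\omega)$ when $Z=V(T_j)$.
We say that $A$ is {\it elliptic in $T_j$ at $\omega$} if $\fix_A^j(\omega)$ is non-empty.

\begin{lem}\label{lem-free}
If $A$ is infinite and $Z$ is countable, then any finitely many points of $\fix_A^Z(\omega)$ have non-trivial common stabilizer in $\Lambda$.
\end{lem}

\begin{proof}
Passing to the tuples with trivial stabilizer, it suffices to show that an $A$-field $F$ is empty if $\Lambda$ acts freely on $Z$.
For $z\in Z$ and $N\geq 1$, the set of $\omega$ with $z\in F(\omega)$ and $|F(\omega)|\leq N$ is $A$-invariant and has measure at most $Nm(\Sigma /\Lambda)$.
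It is null because $A$ is infinite and has a fundamental domain.
\end{proof}

On the set where $A$ is not elliptic in $T_j$, an $A$-field in $\partial T_j$ has at most two points.
Indeed, the medians of triples of distinct ends would form an $A$-field of vertices.
Maximizing $\int_{\Sigma /\Lambda}|F|\,dm$, we obtain a largest $A$-field in $\partial T_j$ on this set.
We denote it by $\partial_A^j(\omega)$, and put $\partial_A^j(\omega)=\emptyset$ where $A$ is elliptic in $T_j$.

\begin{lem}\label{lem-basic}
Let $A$ be a subgroup of $\Gamma$.
\begin{enumerate}
\item[(i)] For $g\in \Gamma$, we have $\fix_{gAg^{-1}}^Z(g\omega)=\fix_A^Z(\omega)$ and $\partial_{gAg^{-1}}^j(g\omega)=\partial_A^j(\omega)$.
\item[(ii)] The maps $\fix_A^Z$ and $\partial_A^j$ depend only on the commensurability class of $A$.
They are therefore invariant under the commensurator of $A$ in $\Gamma$.
\item[(iii)] If $A$ is amenable and is not elliptic in $T_j$ at $\omega$, then $\partial_A^j(\omega)\neq \emptyset$.
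\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) is immediate.
If $A'$ has finite index in $A$, then the union of the $A$-translates of an $A'$-field is an $A$-field.
This gives assertion (ii).

The set $\overline{T}_j=V(T_j)\cup \partial T_j$ is compact and metrizable for the topology generated by half-trees.
Since $A$ is amenable, there is an $A$-invariant and $\Lambda$-equivariant Borel map from $\Sigma$ into $\prob(\overline{T}_j)$ (see Section 4.3 in \cite{zimmer}).
A probability measure $\nu$ on $\overline{T}_j$ determines a non-empty finite subset of $\overline{T}_j$ equivariantly.
If $\nu$ has atoms, take those of largest mass.
Otherwise do the same for the image of $\nu^{\otimes 3}$ under the median map.
We obtain a nowhere empty $A$-field in $\overline{T}_j$, and assertion (iii) follows.
\end{proof}

\begin{lem}\label{lem-escape}
Let $a\in \Gamma$, and let $\Sigma_0$ be the set where $\langle a\rangle$ is not elliptic in $T_j$.
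For any $\Lambda$-equivariant Borel map $o\colon \Sigma \rightarrow V(T_j)$, we have
\[\inf_{k\geq 1}\int_{\Sigma_0/\Lambda}\exp(-d(o(\omega), o(a^k\omega)))\,dm(\omega)=0.\]
\end{lem}

\begin{proof}
The kernel $\exp(-d(s, s'))$ on a tree is positive definite.
Let $\mathcal{H}$ be the Hilbert space spanned by unit vectors $\zeta_s$, $s\in V(T_j)$, with these inner products.
The element $a$ acts unitarily on the space of $\Lambda$-equivariant maps $\Sigma_0\rightarrow \mathcal{H}$ that are square integrable over $\Sigma_0/\Lambda$.
If the infimum is positive, then the mean ergodic theorem, applied to $\omega \mapsto \zeta_{o(\omega)}$, gives a non-zero $a$-invariant map $\zeta$ in this space.

Where $\zeta(\omega)\neq 0$, the function $s\mapsto |\langle \zeta(\omega), \zeta_s\rangle|$ is bounded and non-zero, and it tends to zero as $s$ leaves bounded sets.
The set on which it exceeds half of its supremum is thus bounded and non-empty.
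The center of this set is a vertex or an edge.
Hence $\langle a\rangle$ is elliptic on a non-null part of $\Sigma_0$, which is absurd.
\end{proof}

\subsection{Comparing fields of two subgroups}

\begin{lem}\label{lem-pp}
Let $Z$ be an amenable $\Lambda$-space, let $A$ and $A'$ be subgroups of $\Gamma$, and let $F$ be an $A$-field and $F'$ an $A'$-field in $Z$.
\begin{enumerate}
\item[(i)] If $F$ is non-empty on a non-null set, then $A$ is amenable.
\item[(ii)] Suppose that a subset $P$ of $\Gamma$ has infinitely many disjoint left translates under $A$, and that $\Gamma \setminus P$ has infinitely many disjoint left translates under $A'$.
Then $F(\omega)\cap F'(\omega)=\emptyset$.
\end{enumerate}
\end{lem}

\begin{proof}
By restricting the fields, we may assume that $|F|$ and $|F'|$ are bounded.
Let $\mu_n\colon Z\rightarrow \prob(\Lambda)$ be as in the definition of amenability, and let $\kappa \colon \Sigma \rightarrow \Gamma$ be a $\Gamma$-equivariant Borel map.
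Let $\nu_n(\omega, z)\in \prob(\Gamma)$ be the image of $\mu_n(z)$ under $\lambda \mapsto \kappa(\lambda^{-1}\omega)$.
For $g\in \Gamma$ and $\lambda \in \Lambda$, we have
\[\nu_n(g\omega, z)=g\nu_n(\omega, z),\qquad \Vert \nu_n(\lambda \omega, \lambda z)-\nu_n(\omega, z)\Vert \rightarrow 0.\]
Fix a fundamental domain $Y$ for $\Lambda$, and define a measure on $\Gamma$ by
\[\rho_n=\int_Y\sum_{z\in F(\omega)}\nu_n(\omega, z)\,dm(\omega).\]
Its total mass is finite and independent of $n$.
For $a\in A$, the measure $a\rho_n$ is given by the same integral over the fundamental domain $aY$.
Dominated convergence yields $\Vert a\rho_n-\rho_n\Vert \rightarrow 0$.
This proves assertion (i).

In assertion (ii), it follows that $\rho_n(P)\rightarrow 0$.
The measures $\rho_n'$ built from $F'$ satisfy $\rho_n'(\Gamma \setminus P)\rightarrow 0$ for the same reason.
We conclude from the inequality
\[\int_Y|F(\omega)\cap F'(\omega)|\,dm(\omega)\leq \rho_n(P)+\rho_n'(\Gamma \setminus P).\qedhere\]
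\end{proof}

The next lemma says that two invariant lines in one tree, lying over the same vertex of the other tree, cannot share just one end.

\begin{lem}\label{lem-merge}
Let $Z$ be the space of triples $(s, \xi, \xi')$, where $s\in V(T_2)$ and $\xi$, $\xi'$ are distinct ends of $T_1$.
Let $A$ and $A'$ be infinite subgroups of $\Gamma$, and let $F$ be an $A$-field and $F'$ an $A'$-field in $Z$.
Then for a.e.\ $\omega$, if $(s, \xi, \xi')\in F(\omega)$ and $(s, \xi, \xi'')\in F'(\omega)$, then $\xi'=\xi''$.
The same holds with the two trees exchanged.
\end{lem}

\begin{proof}
Replacing $\Sigma$ with its product with a free p.m.p.\ action of $\Gamma$, we may assume that $\Gamma \times \Lambda$ acts freely on $\Sigma$.
Let $S(\omega)$ be the union of $F(g\omega)\cup F'(g\omega)$ over $g\in \Gamma$.
Consider the tuples $(\omega, s, \xi, \xi', \gamma)$ such that $(s, \xi, \xi')\in S(\omega)$ and $\gamma$ is a segment of length three on the line joining $\xi'$ and $\xi$.
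Forget the entry $\xi'$, and let $\Omega$ be the quotient of the resulting set by $\Gamma \times \Lambda$.
This action has a Borel fundamental domain because $(\gamma, s)$ is a frame.
The measure $m$ and the counting measure on the fibers over $\Sigma$ make $\Omega$ a $\sigma$-finite measure space.
Let $\tau \colon \Omega \rightarrow \Omega$ move $\gamma$ one step toward $\xi$.
This map is countable-to-one and preserves the measure of every Borel set on which it is injective.

Fix a Borel subset $U$ of $\Omega$ of finite measure.
For $(s, \xi, \xi')\in S(\omega)$, consider the set of those $\gamma$ on the line for which $(\omega, s, \xi, \gamma)$ represents a point of $U$.
We claim that this set is either empty or unbounded in both directions.
For the triples in $F(\omega)$, the first and last elements of these sets, when they exist, give an $A$-field of frames.
This field is empty by Lemma \ref{lem-free}.
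The same argument applies to $F'$, and the claim follows by $\Gamma$-invariance.

By the claim, the first return map $\tau_U\colon U\rightarrow U$ is defined almost everywhere and is essentially surjective.
The integral of $|\tau_U^{-1}(x)|$ over $x\in U$ equals the measure of $U$, which is finite.
Hence almost every point of $U$ has exactly one preimage.

Now let $U$ run through an increasing sequence of sets of finite measure exhausting $\Omega$, and discard the $\omega$ lying under the exceptional null sets.
Suppose that $\xi'\neq \xi''$.
On each of the two lines, choose a segment of length three disjoint from the other line.
For large $U$, these segments give two points of $U$.
Their forward orbits under $\tau_U$ meet, and neither point lies in the forward orbit of the other.
The first common point of the two orbits then has two preimages, a contradiction.
\end{proof}

\section{Ellipticity of vertex groups}\label{sec-ell}

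From now on, both $\Gamma$ and $\Lambda$ satisfy Assumption $(\star)$, and $(\Sigma, m)$ is a coupling of them.
Their square complexes are denoted by $X_{\Gamma}$ and $X_{\Lambda}$.
We keep the symbols $T_1$ and $T_2$ for the trees of $\Lambda$, and write $T_1^{\Gamma}$ and $T_2^{\Gamma}$ for those of $\Gamma$.
The goal of this section is the following:

\begin{thm}\label{thm-ell}
For every $u\in V(X_{\Gamma})$, the group $\Gamma_u$ is elliptic in both $T_1$ and $T_2$ at almost every point of $\Sigma$.
\end{thm}

Let $e$ be an edge with origin $u$.
We denote by $J_u(\omega)$ the set of $j\in \{ 1, 2\}$ such that $\Gamma_e$ is not elliptic in $T_j$ at $\omega$.
By Lemma \ref{lem-basic} (ii), this set does not depend on the choice of $e$.

\begin{lem}\label{lem-prop}
For a.e.\ $\omega$, if $J_u(\omega)$ is empty for some $u$, then for every $v\in V(X_{\Gamma})$, the group $\Gamma_v$ is elliptic in both trees at $\omega$.
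\end{lem}

\begin{proof}
Let $e$ have origin $u$.
Where $J_u$ is empty, each of the sets $\fix_{\Gamma_e}^j(\omega)$ is non-empty, and has diameter at most two by Lemmas \ref{lem-free} and \ref{lem-fix} (iii).
Since $\Gamma_u$ commensurates $\Gamma_e$, the centers of these sets give $\Gamma_u$-fields.
Thus $\Gamma_u$ is elliptic in both trees at $\omega$.
If $u'\rightarrow u$, then the stabilizer of this edge lies in $\Gamma_u$, so $J_{u'}(\omega)$ is empty as well.
Every vertex is joined to $u$ by an oriented path, because every edge lies in an oriented cycle.
The lemma follows.
\end{proof}

\subsection{Non-amenable vertex groups}

\begin{prop}\label{prop-cent}
Suppose that $a\in \Gamma$ commutes with a free subgroup $C$ of rank two.
Then $\langle a\rangle$ is elliptic in both trees at almost every point.
\end{prop}

\begin{proof}
By symmetry, it is enough to consider $T_1$.
In this proof, $a_i$ and $F_1$ refer to the group $\Lambda$.
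Assume that the set $\Sigma_0$ where $\langle a\rangle$ is not elliptic in $T_1$ has positive measure.
Both $\Sigma_0$ and the field $\partial =\partial_{\langle a\rangle}^1$ are invariant under $a$ and $C$, and $\partial$ is non-empty on $\Sigma_0$.
Let $b$ range over two free generators of $C$, and put $\varepsilon =1/12$.
We will produce elements contradicting Lemma \ref{lem-strip}.

We twice replace $\Sigma_0$ with its product with a probability space on which $\Lambda$ acts preserving the measure and $\Gamma$ acts trivially.
Points of the product are denoted by $z$.
The probability of a $\Lambda$-invariant condition on $z$ refers to the normalized measure on the quotient by $\Lambda$.
It is preserved by $a$ and $C$.

First we find an edge of $T_1$ that is nearly invariant under $C$.
Choose a $\Lambda$-equivariant Borel map $o\colon \Sigma \rightarrow V(T_1)$.
Let $R_n(\omega)$ consist of the first $n$ edges of each ray from $o(\omega)$ to a point of $\partial(\omega)$.
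Then
\[|R_n(\omega)|\geq n,\qquad |R_n(\omega)\triangle R_n(b\omega)|\leq 4d(o(\omega), o(b\omega)).\]
Take the product with $[0, 1]^{E(T_1)}$, which gives independent uniform labels to the edges of $T_1$.
Let $h(z)$ be the edge in $R_n(\omega)$ with the least label.
Fix $n$ so large that for each $b$, we have $h(bz)=h(z)$ with probability greater than $1-\varepsilon$.
Choose a $\Lambda$-equivariant Borel map $z\mapsto \sigma(z)\in \Lambda$ with $h(z)=\sigma(z)F_1$.
There is $M$ such that for each $b$, with probability greater than $1-\varepsilon$, the element $\sigma(z)^{-1}\sigma(bz)$ is a word of length at most $M$ in $a_1^{\pm 1}$ and $a_3^{\pm 1}$.

Next we cut long syllables.
Fix an integer $L>M/\varepsilon$.
Consider the graph on $\Lambda$ with edges $\{ x, xa_1\}$ and $\{ x, xa_3\}$.
It is a forest whose components are the cosets of $F_1$.
On each line $x\langle a_1\rangle$ and $x\langle a_3\rangle$, delete every $L$-th edge, choosing the phases uniformly and independently.
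Take the product with the space of these choices.
Call $z$ {\it $b$-good} if $\sigma(z)$ and $\sigma(bz)$ are joined in the remaining graph.
This has probability greater than $1-2\varepsilon$.
Observe that if $x$ and $y$ are joined in the remaining graph, then $x^{-1}y$ is $L$-bounded.

The edge $h(z)$ lies within distance $n$ of $o(\omega)$.
By Lemma \ref{lem-escape}, there is $k$ such that $d(h(z), h(a^kz))>2L$ with probability greater than $1-\varepsilon$.
Put
\[x(z)=\sigma(z)^{-1}\sigma(a^kz).\]
We can then choose a finite subset $Q$ of $\Lambda$ such that $d(F_1, xF_1)>2L$ for all $x\in Q$, and such that $x(z)\in Q$ with probability greater than $1-\varepsilon$.

Given $z$, call the edge $\{ g, bg\}$ of the Cayley tree of $C$ {\it open} if $gz$ and $a^kgz$ are $b$-good and both $x(gz)$ and $x(bgz)$ belong to $Q$.
This is an invariant percolation on a $4$-regular tree, in which each edge is open with probability greater than $1-6\varepsilon =1/2$.
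Its expected degree exceeds two.
If all clusters were finite, then averaging over clusters would give expected degree less than two, since a finite tree has fewer edges than vertices (compare \cite{al}).
Hence there is an infinite cluster $K$ with positive probability.

The map $g\mapsto \sigma(gz)$ on $C$ is finite-to-one for a.e.\ $z$.
Indeed, each level set of $\sigma$ has finite measure, and $C$ has a fundamental domain.
As $Q$ is finite, there are $g, g'\in K$ with $\sigma(gz)\neq \sigma(g'z)$ and $x(gz)=x(g'z)$.
Call the latter element $x\in Q$, and put
\[w=\sigma(gz)^{-1}\sigma(g'z),\qquad w'=\sigma(a^kgz)^{-1}\sigma(a^kg'z).\]
Then $w\neq 1$ and $w'=x^{-1}wx$.
Following the open path from $g$ to $g'$ and using that $a$ commutes with $C$, we see that $w$ and $w'$ are $L$-bounded elements of $F_1$.
This contradicts Lemma \ref{lem-strip}.
\end{proof}

\subsection{Amenable vertex groups}

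The following proposition is the one needed for Higman's group.

\begin{prop}\label{prop-amen}
The conclusion of Theorem \ref{thm-ell} holds if all vertex stabilizers of $X_{\Gamma}$ and $X_{\Lambda}$ are amenable.
\end{prop}

\begin{proof}
Suppose that it fails.
By Lemma \ref{lem-prop}, we may replace $\Sigma$ with an invariant subset of positive measure and assume that $J_u(\omega)$ is non-empty for all $u$ and $\omega$.
For $u\in V(X_{\Gamma})$ and $j=1, 2$, put $E_u^j=\partial_{\Gamma_u}^j$.
We omit $\omega$ from the notation when it is fixed.
The proof rests on the following two properties:
\begin{enumerate}
\item[(a)] If $u\rightarrow v$ and $j\in J_u$, then $\emptyset \neq E_v^j\subset E_u^j$.
\item[(b)] If $u\neq v$, then $E_u^1\times E_u^2$ and $E_v^1\times E_v^2$ are disjoint.
\end{enumerate}

To check (a), let $e$ be the edge from $u$ to $v$.
Since $\Gamma_u$ contains and commensurates $\Gamma_e$, we have $E_u^j=\partial_{\Gamma_e}^j$ wherever $j\in J_u$.
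The group $\Gamma_v$ contains $\Gamma_e$, so it is not elliptic in $T_j$ there, and $E_v^j\subset \partial_{\Gamma_e}^j$.
The set $E_v^j$ is non-empty because $\Gamma_v$ is amenable.

To check (b), choose a hyperplane of $X_{\Gamma}$ separating $u$ and $v$, and let $P$ be the set of $g\in \Gamma$ such that $gu$ lies on the same side as $v$.
In the corresponding tree, that side is contained in a single branch at the image of $u$.
By Lemma \ref{lem-fix} (iv), $P$ has infinitely many disjoint translates under $\Gamma_u$.
Likewise, $\Gamma \setminus P$ has infinitely many disjoint translates under $\Gamma_v$.
Lemmas \ref{lem-amen} and \ref{lem-pp} (ii) give (b).

Properties (a) and (b) hold for any coupling of the two groups, and they rule out $J_u=\{ 1, 2\}$.
We record this for later use:
\begin{enumerate}
\item[(c)] In any coupling of $\Gamma$ and $\Lambda$, each edge group of $\Gamma$ is elliptic in at least one of the trees of $\Lambda$ at almost every point.
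The same is true with $\Gamma$ and $\Lambda$ exchanged.
\end{enumerate}
Thus $J_u$ has exactly one element $j(u)$.
We call it the {\it color} of $u$, and also of the edges with origin $u$.

\begin{claim}\label{claim-color}
For a.e.\ $\omega$, edges of the same type have the same color.
Either all vertices have the same color, or adjacent vertices always have different colors.
\end{claim}

\begin{proof}
Suppose that the color changes exactly twice around some square.
Then its boundary consists of an oriented path of color $1$ from a corner $u$ to another corner $v$, and an oriented path of color $2$ from $v$ to $u$.
By (a), we have $\emptyset \neq E_v^1\subset E_u^1$ and $\emptyset \neq E_u^2\subset E_v^2$.
This contradicts (b).
Hence opposite corners of every square have the same color.
Two squares with a common side share one corner from each opposite pair, so they are colored in the same way.
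Any two squares are joined by a chain of such pairs, and the claim follows.
\end{proof}

\begin{claim}\label{claim-equal}
For a.e.\ $\omega$, if $u\rightarrow v$, then $E_v^{j(u)}=E_u^{j(u)}$.
\end{claim}

\begin{proof}
If there is only one color, apply (a) around a square containing the edge.
Otherwise, fix $v$.
By symmetry, it suffices to work on the $(\Gamma_v\times \Lambda)$-invariant set where $v$ has color $2$ and its neighbors have color $1$.

Let $e$ and $e'$ be edges ending at $v$, with origins $u$ and $u'$.
The group $\Gamma_e$ is elliptic in $T_2$, and $E_v^2$ is a non-empty $\Gamma_e$-field.
Given a $\Gamma_e$-field of vertices, the vertices reached from it by a given number of steps toward a point of $E_v^2$ again form a $\Gamma_e$-field.
Therefore $\fix_{\Gamma_e}^2$ contains a ray to each point of $E_v^2$.
The same holds for $e'$, so $\fix_{\Gamma_e}^2$ and $\fix_{\Gamma_{e'}}^2$ have a common vertex $s$.

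Pick $\xi \in E_v^1$, which lies in $E_u^1\cap E_{u'}^1$ by (a).
Suppose that $E_u^1=\{ \xi, \xi'\}$ and $E_{u'}^1=\{ \xi, \xi''\}$ both have two points.
Then $(s, \xi, \xi')$ belongs to one of a fixed countable family of $\Gamma_e$-fields, and similarly for $(s, \xi, \xi'')$ and $\Gamma_{e'}$.
Lemma \ref{lem-merge} gives $\xi'=\xi''$.
Consequently the union of the sets $E_u^1$ over all $u$ with $u\rightarrow v$ has at most two points.
This union is a $\Gamma_v$-field, and so is contained in $E_v^1$.
\end{proof}

A vertex $s$ of $T_1^{\Gamma}$ or $T_2^{\Gamma}$ corresponds to a connected union of edges of $X_{\Gamma}$ of a single type.
By Claim \ref{claim-color}, these edges have a common color $j$.
By Claim \ref{claim-equal}, the set $E_v^j(\omega)$ is the same for all vertices $v$ of this union.
Denote it by $E(\omega, s)$.
It is a non-empty finite subset of $\partial T_1\sqcup \partial T_2$, and
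\[E((g, \lambda)\omega, g s)=\lambda E(\omega, s),\qquad g\in \Gamma,\ \lambda \in \Lambda.\]

We now read the coupling in the opposite direction.
Let $D$ be the stabilizer in $\Lambda$ of an edge of $X_{\Lambda}$.
By (c), there is a $\Gamma$-equivariant and $D$-invariant Borel map $F$ from $\Sigma$ into the finite subsets of $V(T_1^{\Gamma})\sqcup V(T_2^{\Gamma})$ which is non-empty on a non-null set.
The map
\[\omega \longmapsto \bigcup_{s\in F(\omega)}E(\omega, s)\]
is $\Gamma$-invariant and $D$-equivariant.
Integrate the uniform probability measures on its non-empty values over $\Sigma /\Gamma$.
The result is a non-zero finite $D$-invariant measure on $\partial T_1\sqcup \partial T_2$.
This contradicts Lemma \ref{lem-fix} (v).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ell}]
Suppose that some $\Gamma_u$ is not amenable.
By Lemma \ref{lem-bs} (iii) and Proposition \ref{prop-cent}, the set $J_u$ is empty almost everywhere, and Lemma \ref{lem-prop} gives the conclusion.
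In this case, $\Lambda$ also has a non-amenable vertex group.
For otherwise the $\Lambda$-set $V(T_1)\times V(T_2)$ would be amenable by Lemma \ref{lem-fix} (ii), contrary to Lemma \ref{lem-pp} (i).

By symmetry, if all vertex groups of $\Gamma$ are amenable, then so are those of $\Lambda$.
Proposition \ref{prop-amen} then applies.
\end{proof}

\section{Reduction of couplings}\label{sec-red}

We keep the notation of Section \ref{sec-ell}.
The next theorem is the counterpart of Theorem 4.4 in \cite{kida}, with Theorem \ref{thm-ell} taking the place of property (T).

\begin{thm}\label{thm-red}
There is a Borel map $\Phi \colon \Sigma \rightarrow \isom(X_{\Lambda}, X_{\Gamma})$ such that
\[\Phi((g, \lambda)\omega)=g\Phi(\omega)\lambda^{-1}\]
for all $g\in \Gamma$, $\lambda \in \Lambda$ and a.e.\ $\omega \in \Sigma$.
\end{thm}

\begin{proof}
By Lemma \ref{lem-fix} (ii), there is a $\Lambda$-equivariant map from the countable set of non-empty finite subsets of $V(T_1)\times V(T_2)$ into $V(X_{\Lambda})$.
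By Theorem \ref{thm-ell}, each $\Gamma_u$ has a nowhere empty field in $V(T_1)\times V(T_2)$.
We therefore get a $\Gamma_u$-invariant and $\Lambda$-equivariant Borel map $\Sigma \rightarrow V(X_{\Lambda})$.
Choose one for a representative $u$ of each $\Gamma$-orbit, and translate it.
This gives a Borel family of maps $\psi_{\omega}\colon V(X_{\Gamma})\rightarrow V(X_{\Lambda})$ with
\begin{equation}\label{eq-psi}
\psi_{(g, \lambda)\omega}(gu)=\lambda \psi_{\omega}(u).
\end{equation}
Exchanging the groups, we get a family $\psi_{\omega}'\colon V(X_{\Lambda})\rightarrow V(X_{\Gamma})$.

\begin{claim}\label{claim-inv}
The maps $\psi_{\omega}$ and $\psi_{\omega}'$ are inverse to each other.
In particular, there is essentially only one family satisfying (\ref{eq-psi}).
\end{claim}

\begin{proof}
The map $\omega \mapsto \psi_{\omega}'\psi_{\omega}(u)$ is $\Lambda$-invariant and $\Gamma_u$-equivariant.
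It pushes the measure on $\Sigma /\Lambda$ forward to a finite $\Gamma_u$-invariant measure on $V(X_{\Gamma})$.
By Lemma \ref{lem-fix} (iv), $\{ u\}$ is the only finite orbit of $\Gamma_u$ in $V(X_{\Gamma})$.
Hence $\psi_{\omega}'\psi_{\omega}(u)=u$.
The other composition is treated in the same way.
\end{proof}

\begin{claim}
If $u\rightarrow v$, then $\psi_{\omega}(u)\rightarrow \psi_{\omega}(v)$.
\end{claim}

\begin{proof}
Let $e$ be an edge with origin $u$, and put $S(\omega)=\{\, \psi_{\omega}(v)\mid u\rightarrow v\,\}$.
This set has more than one element.
It is contained in $\fix_{\Gamma_e}^{V(X_{\Lambda})}(\omega)$, because the edges with origin $u$ have commensurable stabilizers.
By Lemmas \ref{lem-free} and \ref{lem-fix} (i), any finitely many points of $S(\omega)$ lie in a convex union of edges with a common origin.
That origin is determined by any two distinct points of the union, as the origin of the edges on the geodesic between them.

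Hence there is a unique vertex $c(\omega)$ such that $c(\omega)\rightarrow y$ for every $y\in S(\omega)\setminus \{ c(\omega)\}$.
As $u$ varies, these vertices form a family satisfying (\ref{eq-psi}).
Claim \ref{claim-inv} shows that $c(\omega)=\psi_{\omega}(u)$.
This vertex is not in $S(\omega)$ since $\psi_{\omega}$ is injective.
\end{proof}

The last claim also holds for $\psi_{\omega}'$, which is thus an isomorphism of the oriented $1$-skeleta.
In a CAT$(0)$ square complex, every embedded cycle of length four bounds a unique square.
Hence $\psi_{\omega}'$ extends to an element $\Phi(\omega)$ of $\isom(X_{\Lambda}, X_{\Gamma})$.
\end{proof}

We recall Definition 3.3 of \cite{kida} in the case we need.
A subgroup $H$ of a countable group $G$ is {\it coupling rigid} with respect to $G$ if the following two conditions hold.
First, every coupling of $H$ with itself admits an $(H\times H)$-equivariant Borel map into $G$, for the action by left and right multiplication.
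Second, every non-neutral element of $G$ has infinitely many conjugates under $H$.

\begin{cor}\label{cor-cr}
Under Assumption $(\star)$, the group $H$ is coupling rigid with respect to $\widehat{H}$.
\end{cor}

\begin{proof}
The first condition follows from Theorem \ref{thm-red} and Proposition \ref{prop-comb}.
An element of $\widehat{H}$ with finitely many conjugates commutes with a finite index subgroup of each $H_u$.
That subgroup fixes no vertex of $X$ other than $u$.
The element therefore fixes every vertex and is neutral.
\end{proof}

\section{Rigidity of the groups and of their actions}\label{sec-rig}

We deduce the theorems in Section \ref{sec-int} from Corollary \ref{cor-cr} and the following two known results.
The first is due to Furman \cite{furman-mer}.
We use it in the form given in Theorem 3.5 of \cite{kida}.

\begin{thm}\label{thm-furman}
Let $H$ be coupling rigid with respect to a countable group $G$, and let $\Sigma$ be a coupling of $H$ and a discrete group $\Delta$.
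Then there are a homomorphism $\rho \colon \Delta \rightarrow G$ with finite kernel and a Borel map $\Phi \colon \Sigma \rightarrow G$ with $\Phi((g, \delta)\omega)=g\Phi(\omega)\rho(\delta)^{-1}$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{ioana}}]\label{thm-ioana}
Let $G=G_1\ast_FG_2$ with $[G_1: F]\geq 2$ and $[G_2: F]\geq 3$, and suppose that finitely many conjugates of $F$ have finite intersection.
Then the crossed product of any ergodic free p.m.p.\ action of $G$ has only one Cartan subalgebra up to unitary conjugacy.
\end{thm}

\begin{lem}\label{lem-wm}
The splitting (\ref{eq-ama}) satisfies the hypothesis of Theorem \ref{thm-ioana}.
\end{lem}

\begin{proof}
All vertices of the two trees have infinite valence by Lemma \ref{lem-fix} (iv).
Let $h$ be the edge $F_1$ of $T_1$.
If $T_2(h)$ were all of $T_2$, then any two hyperplanes of opposite parity would cross, and the links of $X$ would be complete bipartite graphs.
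This is not the case since $B_1\neq A_1A_2$.
We can thus choose a vertex $y$ of $T_2$ at distance two from $T_2(h)$, and $g\in H_y$ moving the edge at $y$ that points toward $T_2(h)$.
The subtrees $T_2(h)$ and $gT_2(h)$ are at distance four.
The group $F_1\cap gF_1g^{-1}$ fixes the segment between them, and also fixes $h$.
It is trivial by Lemma \ref{lem-fix} (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gen}]
Let $\Sigma$ be a coupling of $H$ and $\Delta$, and apply Theorem \ref{thm-furman} with $G=\widehat{H}$.
The map $\Phi$ induces an $H$-equivariant map $\Sigma /\Delta \rightarrow \widehat{H}/\rho(\Delta)$.
Since $\Sigma /\Delta$ has finite measure, $H$ has a finite orbit in $\widehat{H}/\rho(\Delta)$.
Hence $\rho(\Delta)$ has finite index, and assertion (i) follows.
Assertion (ii) follows from Theorem \ref{thm-red} and Proposition \ref{prop-comb}.

In assertion (iii), Theorem \ref{thm-ioana} allows us to assume that the isomorphism matches the two Cartan subalgebras.
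The actions are then orbit equivalent by \cite{singer}.
By Corollary \ref{cor-cr} and Lemma 3.9 in \cite{kida}, $\widehat{H}$ is the abstract commensurator of $H$.
Proposition 3.10 in \cite{kida} applies to any group with infinite conjugacy classes that is coupling rigid with respect to its countable abstract commensurator.
It says that an ergodic free p.m.p.\ action of such a group is virtually conjugate to every free p.m.p.\ action orbit equivalent to it.
This gives assertion (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-hig}]
For $H=\hig$, we have $R=\Z/4\Z$.
Since $\hig$ has no proper subgroup of finite index \cite{higman}, the finite index subgroups of $\widehat{H}$ are exactly the subgroups containing $\hig$.
Each of them other than $\hig$ contains the rotation of order two.
The theorem now follows from Theorem \ref{thm-gen} (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-action}]
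Put $H=\hig$.
As above, the actions are orbit equivalent.
By \cite{furman-oer}, there is an ergodic coupling $(\Sigma, m)$ of $H$ and $\Delta$ with $m(\Sigma /H)=m(\Sigma /\Delta)$ such that the given actions are $H\acts \Sigma /\Delta$ and $\Delta \acts \Sigma /H$.
Take $\rho$ and $\Phi$ as in Theorem \ref{thm-furman}.
We have seen that $\rho(\Delta)$ contains $H$.

By ergodicity, $\Phi$ takes its values in a single double coset $Hf\rho(\Delta)$.
Replacing $\Phi$ with $\Phi f^{-1}$ and conjugating $\rho$ by $f$, we may assume that this double coset is $\rho(\Delta)$.
Put $U=\Phi^{-1}(1)$.
Then
\[m(\Sigma /H)=[\rho(\Delta): H]\, m(U),\qquad m(\Sigma /\Delta)=m(U)/|\ker \rho |.\]
These numbers are equal, so $\rho$ is an isomorphism from $\Delta$ onto $H$, and $U$ is a fundamental domain for both groups.
When the two quotients are identified with $U$, both $\delta \in \Delta$ and $\rho(\delta)\in H$ act by $\omega \mapsto (\rho(\delta), \delta)\omega$.
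The two actions are therefore conjugate.
\end{proof}

\end{document}
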